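\documentclass[a4paper,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\p}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\sm}{sm}

\begin{document}

\title[Higher normality and multiple loci]
{On the higher normality and the multiple loci of integral subvarieties of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\p^r$ be an integral subvariety of dimension $n$ and codimension $c$, with arbitrary singularities, whose true $(k+1)$-secant lines fill up $\p^r$. We prove that $X$ is $k$-normal if $n>(k+1)(c-1)$. This bound is sharp for every $k$ and every $c$, and the assumption on secant lines is necessary already in codimension two. For smooth varieties and $k=2$ we determine when that assumption fails, and we extend the reducibility of the triple curve of a non-quadratically normal threefold of $\p^5$ to higher codimension.
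\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X\subset\p^r$ is an integral complex subvariety of dimension $n$ and codimension $c\geq2$, and $k\geq 1$. We call $X$ \emph{$k$-normal} when every section of $\OO_X(k)$ is the restriction of a form of degree $k$. A conjecture of Zak predicts this for smooth $X$ with $n>(k+1)(c-1)$ (cf.\ \cite[\S5]{gp}). The case $k=1$ is his theorem on linear normality \cite{zak}.

A line is \emph{$m$-secant} if it meets $X$ in a scheme of length at least $m$, and \emph{true} $m$-secant if this already holds for the smooth locus $X_{\sm}$. Fix a general $P\in\p^r$. The points of $X$ on $m$-secant lines through $P$ form the \emph{$m$-tuple locus}. The closure of those on true $m$-secant lines through $P$ is the \emph{true $m$-tuple locus}.

De Poi, Mezzetti and Sierra \cite{dms} showed that an integral threefold of $\p^5$ with non-empty irreducible true triple curve is $2$-normal. They also treated the case $c=2$, $n=k+1$. In higher codimension Brandigi \cite{bra}, extending a method of Ran, proved that a smooth $X$ with non-empty $(k+1)$-tuple locus is $k$-normal when $2(c+1)k\leq n-c$ and $(k+1)((c+1)k-1)\leq n-1$. For $k=1$, irreducibility of the double locus was used in \cite{lr}.

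Our main result covers all degrees, codimensions and singularities:

\begin{thm}\label{thm:main}
Assume that the true $(k+1)$-tuple locus of $X$ is non-empty and that $X$ is not $k$-normal. Then:
\begin{enumerate}
\item[(i)] $n\leq(k+1)(c-1)$;
\item[(ii)] the true $(k+1)$-tuple locus is reducible;
\item[(iii)] if $n=(k+1)(c-1)$, the $(k+2)$-secant lines fill up $\p^r$. If in addition $\dim\Sing X\leq c-2$, the true $(k+1)$-tuple locus has at least $k+2$ irreducible components.
\end{enumerate}
\end{thm}

Equality in (i) is attained by the projected Severi varieties, by the Palatini scroll and by a sixfold of $\p^9$ (see \cite{pes}). Related congruences of lines in codimension two and three are studied in \cite{dm} and \cite{dfmr}. We show that equality is always attained:

\begin{thm}\label{thm:sharp}
For every $k\geq1$ and $c\geq2$ there is an integral $X$ of codimension $c$ and dimension $(k+1)(c-1)$ which has non-empty true $(k+1)$-tuple locus and is not $k$-normal. If $c\geq3$, there are such varieties of arbitrarily large degree.
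\end{thm}

Without the assumption on secant lines, no bound polynomial in $k$ can replace (i):

\begin{thm}\label{thm:nec}
For every $a\geq5$ there is an integral $X$ of codimension two and dimension $\binom{2a-2}{a-1}+a-3$ which is not $(2a^2-3a-1)$-normal.
\end{thm}

Smooth varieties behave better. A smooth threefold of $\p^5$ with empty triple curve lies on a quadric \cite{kwak}, and this is how the non-emptiness assumption is removed in \cite{dms}. We prove the following analogue:

\begin{thm}\label{thm:empty}
Let $X$ be smooth and non-degenerate, with $c\geq3$ and $n\geq3(c-1)$. If $n=3(c-1)$, assume that no hyperplane is tangent to $X$ along a subvariety of dimension $c-1$. Then the triple locus of $X$ is empty if and only if $X$ lies on a quadric, and in that case $X$ is $2$-normal.
\end{thm}

By Zak's theorem on tangencies, a contact locus never has dimension greater than $c-1$. Theorems \ref{thm:main} and \ref{thm:empty} give at once:

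\begin{cor}\label{cor:smooth}
Let $X$ be as in Theorem \ref{thm:empty}. If $X$ is not $2$-normal, then $n=3(c-1)$, $X$ lies on no quadric, its $4$-secant lines fill up $\p^r$, and its triple locus has at least four components.
\end{cor}

For comparison, \cite{bra} obtains $2$-normality when $n\geq6c+4$ and a Chern class of the normal bundle does not vanish. Section \ref{fr} lists what we leave open.

\section{Interpolation along multisecant lines}

Let $\HH_m$ be the projective scheme of pairs $(L,\zeta)$, where $L$ is a line and $\zeta\subset L\cap X$ has length $m$. It lies in a $\p^m$-bundle over the Grassmannian. Near a pair with $\zeta\subset X_{\sm}$ it is defined by $mc$ equations, so each component $Z$ through such a pair satisfies
\begin{equation}\label{eq:dim}
\dim Z\geq2r-2-m(c-1).
\end{equation}
For a family of lines $Z$, let $\pi\colon I_Z\to\p^r$ be the natural map from the tautological $\p^1$-bundle. We call $Z$ \emph{filling} if $\pi$ is dominant.

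Fix $s\in H^0(\OO_X(k))$. For $(L,\zeta)\in\HH_{k+1}$, exactly one form of degree $k$ on $L$ agrees with $s$ on $\zeta$. For $Z\subset\HH_{k+1}$ these forms give a regular section
\[
t\in H^0(I_Z,\pi^*\OO(k)),
\]
the \emph{interpolant}. For $k=2$ its graph is essentially the variety of $3$-secant conics of \cite{dms}. A pair $(L,\eta)\in\HH_{k+2}$ is \emph{bad} if no form of degree $k$ on $L$ agrees with $s$ on $\eta$. This forces $L\not\subset X$.

\begin{lem}\label{lem:bad}
Let $B\subset\HH_{k+2}$ be an irreducible closed subvariety whose general member is bad. Then $\dim B\leq r-1$, and $B$ is filling if equality holds.
\end{lem}

\begin{proof}
Let $P\notin X$, and choose coordinates $(v,z)\in\C^r\times\C$ with $P=(0,1)$. If $L$ joins $P$ to $(v,0)$, then $\eta$ is defined by a monic polynomial of degree $k+2$ in $z$. So $s|_\eta$ is represented by a unique polynomial of degree at most $k+1$. Its coefficient $\sigma$ of $z^{k+1}$ is non-zero exactly when $(L,\eta)$ is bad.

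Now $\sigma$ is homogeneous of degree $-1$ in $v$. Hence it is a section of the pull-back of $\OO(-1)$ under the finite map $\pi^{-1}(P)\to\p^{r-1}$, and it vanishes on every positive-dimensional component of $\pi^{-1}(P)$. Therefore $\pi\colon I_B\to\p^r$ is generically finite.
\end{proof}

\begin{prop}\label{prop:trace}
Assume that $s$ is not the restriction of a form, and let $Z\subset\HH_{k+1}$ be an irreducible closed filling subvariety. Then $\dim Z\leq r+c-2$.

If equality holds, there is an irreducible $T\subset I_Z$ of dimension $r-1$ with $\pi(T)=X$ and with the following properties. Its general point $(L,\zeta,x)$ has $x\notin\zeta$, the pair $(L,\zeta+x)$ is bad, and these lines fill up $\p^r$.
\end{prop}

\begin{proof}
The image of $(\pi,t)$ in the total space of $\OO_{\p^r}(k)$ is complete, so it is finite over $\p^r$. It is thus a hypersurface, with an equation
\[
\Psi(x,u)=u^d+a_1(x)u^{d-1}+\dots+a_d(x),\qquad \deg a_i=ik.
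\]
Suppose that $t=s(x)$ on all of $\pi^{-1}(x)$ for general $x\in X$. Then $\Psi(x,u)=(u-s(x))^d$, so $s=-a_1/d$ on $X$, against our assumption.

Hence $t\neq\pi^*s$ on some component $T$ of $\pi^{-1}(X)$ dominating $X$. As $\p^r$ is smooth, $\dim T\geq\dim Z+1-c$. At a general point $(L,\zeta,x)$ of $T$ we have $t(x)\neq s(x)$. So $x\notin\zeta$, and $\zeta+x$ is a bad subscheme of $X$. The map $(L,\zeta,x)\mapsto(L,\zeta+x)$ is finite, and we apply Lemma \ref{lem:bad} to the image of $T$.
\end{proof}

We also need the standard deformation argument behind the secant lemmas (cf.\ \cite{ran}).

\begin{lem}\label{lem:focal}
Let $F$ be an irreducible filling family of lines with $m$ distinct marked points $x_1,\dots,x_m\in X$. If $\dim F\geq2r-2-m(c-1)$, then each $x_i$ sweeps out a dense subset of $X$.
\end{lem}

\begin{proof}
Let $S_i$ be the closure of the locus of $x_i$. At a general member, the tangent space to $F$ embeds in $H^0(N')$. Here $N'\subset N_{L/\p^r}$ consists of the sections whose value at each $x_i$ comes from $T_{x_i}S_i$. Its colength is at least $\sum(\codim S_i-1)$. Since $F$ is filling, $N'$ is generically generated by its sections, so $H^1(N')=0$. Thus $\dim F\leq2r-2-\sum(\codim S_i-1)$, which forces $S_i=X$.
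\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We use the Aligned Hilbert Scheme Theorem of Gruson and Peskine \cite{gp} for the smooth quasi-projective variety $X_{\sm}$. It concerns the subschemes $m_1x_1+\dots+m_lx_l$ of $X_{\sm}$, the $x_i$ possibly coinciding, that lie on a line through a general $P$. They form a smooth scheme, which is empty or of pure dimension $r-1+l-c\sum m_i$.

\begin{proof}[Proof of Theorem \ref{thm:main}] There are four steps.

\textbf{Step 1:} \emph{Set up.} Choose $s\in H^0(\OO_X(k))$ which is not the restriction of a form. By hypothesis $\HH_{k+1}$ has a filling component $Z$ whose general member lies in $X_{\sm}$.

For general $P$, let $H(P)$ be the scheme of pairs $(L,\zeta)\in\HH_{k+1}$ with $P\in L$ and $\zeta\subset X_{\sm}$. By the theorem just quoted, a general member of any component of $H(P)$ is reduced and equals $L\cap X_{\sm}$. So distinct components of $H(P)$ give distinct components of the family of true $(k+1)$-secant lines through $P$. The true $(k+1)$-tuple locus projects onto the closure of that family. Hence it has at least as many components as $H(P)$.

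\textbf{Step 2:} \emph{The bound.} Inequality \eqref{eq:dim} reads
\[
\dim Z\geq(r+c-2)+n-(k+1)(c-1).
\]
So (i) follows from Proposition \ref{prop:trace}.

\textbf{Step 3:} \emph{Reducibility.} The value $t(P)$ is a regular function on the projective scheme of all $(L,\zeta)\in\HH_{k+1}$ with $P\in L$. It is therefore constant on each component of $H(P)$. If $H(P)$ were irreducible, the polynomial $\Psi$ above would have degree $d=1$, and $t$ would be the pull-back of a form. That form would agree with $s$ on every $\zeta$ in $Z$. By Lemma \ref{lem:focal} it would agree with $s$ on $X$. This proves (ii).

\textbf{Step 4:} \emph{The extremal case.} Let $n=(k+1)(c-1)$. Proposition \ref{prop:trace} provides $T$, so the $(k+2)$-secant lines fill up $\p^r$.

Assume that $\dim\Sing X\leq c-2$. The lines joining a point of $X$ to a different point of $\Sing X$ form a family of dimension at most $r-2$. So a general member of $T$ has $\zeta+x\subset X_{\sm}$. Thus a general $P$ lies on the line of a bad pair $(L,\eta)$ with $\eta\subset X_{\sm}$. Since $r-1+(k+1)-(k+2)c=-1$, the scheme $\eta$ is reduced, say $\eta=x_0+\dots+x_{k+1}$.

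Let $t_i$ interpolate $s$ on $\eta-x_i$. For $i\neq j$ the form $t_i-t_j$ is non-zero because $\eta$ is bad. Its $k$ zeros are the points of $\eta-x_i-x_j$. Hence the $k+2$ values $t_i(P)$ are distinct, and the pairs $(L,\eta-x_i)$ lie in distinct components of $H(P)$.
\end{proof}

\section{Proofs of Theorems \ref{thm:sharp} and \ref{thm:nec}}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
\textbf{Step 1:} \emph{Codimension two.} We start from the focal locus of a linear congruence, as in \cite{dm}. Put $m=k+2$ and $U=\C^{m+2}$. Let $W\subset\bigwedge^2U^*=H^0(\Omega_{\p(U)}(2))$ be a general subspace of dimension $m$, and set
\[
K_x=\{\omega\in W:\omega(x,\cdot)=0\}.
\]
The bundle $\Omega(2)$ is globally generated. So the degeneracy scheme $X_0=\{K_x\neq0\}$ is Cohen--Macaulay of codimension two, smooth in codimension three, and has a resolution
\begin{equation}\label{eq:res}
0\to W\otimes\OO\to\Omega(2)\to\II_{X_0}(m)\to0.
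\end{equation}
This gives $H^1(\II_{X_0})=0$. So $X_0$ is connected and normal, hence integral. Let $C^\circ$ be the dense open subset of its affine cone where $\dim K_x=1$.

The map $\Omega(2)\to\OO(m)$ is contraction with a polynomial map $f\colon U\to U$ of degree $k+1$. On $X_0$ we have $f(x)=s_0(x)x$ with $s_0\in H^0(\OO_{X_0}(k))$. Suppose that $s_0$ came from a form $G$. Since $H^0(\II_{X_0}(k+1))=0$, we would get $f(x)=G(x)x$ identically, and the contraction would be zero. So $s_0$ is not the restriction of a form.

For $\omega\in W$ we have $\omega(x,f)=\omega(f,f)=0$. So $\omega(f,\cdot)$ is a section of $\Omega(k+2)$ killed by $f$. By \eqref{eq:res} there is an endomorphism $A(x)$ of $W$, with entries of degree $k$, such that $\omega(f(x),\cdot)=(A(x)\omega)(x,\cdot)$. Consequently
\begin{equation}\label{eq:A}
(A(x)-s_0(x))W\subset K_x\qquad\text{for }x\in C^\circ.
\end{equation}

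\textbf{Step 2:} \emph{Higher codimension.} Put $E=\Hom(W,\C^{c-2})$. Let $g\colon E\to E$ be a general homogeneous map of degree $\delta\geq1$, so that $g^{-1}(0)=0$. Define $X\subset\p(U\oplus E)$ as the closure of
\[
\{(x,y):x\in C^\circ,\ g(y)K_x=0\}.
\]
For $c=2$ this is $X_0$. In general the set is locally cut out by $c-2$ equations in $C^\circ\times E$. All its fibres over $C^\circ$ have codimension $c-2$, and the general one is integral by Bertini's theorem. Hence $X$ is integral of codimension $c$. We have $r-1=m(c-1)$, so $n=(k+1)(c-1)$. For general $x\in C^\circ$, the linear section $X\cap\p(\C x\oplus E)$ has a component of degree $\delta^{c-2}$. So $\deg X\geq\delta^{c-2}$.

By \eqref{eq:A}, on a dense open subset of $X$ we have
\[
f(x)=s_0(x)\,x,\qquad g(y)A(x)=s_0(x)\,g(y).
\]
The entries of $x$ and $g(y)$ have no common zero. Hence $s_0(x)$ extends to a regular section of $\OO_X(k)$. It is not the restriction of a form, because this already fails on $X_0\subset X\cap\{y=0\}$.

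\textbf{Step 3:} \emph{Secant lines.} Every $x\in U$ lies in a two-dimensional subspace $L$ isotropic for $W$. Such an $L$ gives a pencil of $m\times m$ matrices $L\to\Hom(W,(U/L)^*)$. The triples $(x,L,W)$ form an irreducible variety, and the pencil can be prescribed arbitrarily. So for general $W$ and $x$, the pencil is invertible at $x$ and has $m$ distinct singular members $x_i=x'+z_ix$. Their kernels $K_{x_i}$ are lines that span $W$.

Given $y\in E$, consider the equations
\[
g(y'+z_iy)K_{x_i}=0,\qquad i=1,\dots,m.
\]
These are $\dim E$ equations in $y'\in E$, and their leading forms vanish simultaneously only at $y'=0$. So they have a solution. The line joining $(x,y)$ and $(x',y')$ then meets $X$ in $m$ distinct points.

We obtain a filling family, of dimension at least $r-1=2r-2-m(c-1)$. By Lemma \ref{lem:focal} its general member is a true $m$-secant line.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nec}]
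We use an ideal found by McCullough \cite{mcc}. Take variables $x_1,\dots,x_a$ and one variable $y_M$ for each monomial $x^M$ of degree $a-1$. Thus $r+1=a+\binom{2a-2}{a-1}$. Put
\[
q=\sum_Mx^My_M,\qquad g=(x_1^a,\dots,x_a^a,q),
\]
and let $J$ be the ideal generated by the entries of $g$. The monomial $p=\prod x_i^{a-1}$ is not in $J$. On the other hand $x_ip\in J$, and $y_Mp\equiv(p/x^M)q$ modulo the $x_i^a$. So $p$ lies in the saturation of $J$. It follows that the reflexive sheaf
\[
\FF=\ker\bigl(g\colon\OO^{a+1}\to\OO(a)\bigr)
\]
satisfies $H^1(\FF(a^2-2a))\neq0$.

For $a\geq5$ we have $\binom{2a-2}{a-1}\geq(a-1)\binom{a+1}{2}+a$. So we can form skew matrices $A_1,\dots,A_{a-1}$ of size $a+1$ whose entries above the diagonal are distinct variables $y_M$, with no $x^M$ a pure power. The vectors $A_jg$ define a map
\[
\phi\colon\OO(-a-1)^{a-1}\to\FF.
\]
Where $x_i\neq0$, we may use $q$ as a coordinate in place of the variable attached to $x_i^{a-1}$. For fixed $(x,q)$, the map $(A_j)\mapsto(A_jg)$ is a linear surjection onto $(g^\perp)^{a-1}$. Hence on $\{x\neq0\}$ the degeneracy scheme of $\phi$ is a locally trivial family of cones over a generic determinantal variety. It is integral of codimension two. Let $X$ be its closure.

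On $\{x\neq0\}$ the cokernel of $\phi$ is $\II_X(a^2-a-1)$. Along $\{x=0\}$, which has codimension $a\geq3$, this cokernel has depth at least two. So the identification holds on all of $\p^r$. Therefore $H^1(\FF(a^2-2a))$ injects into $H^1(\II_X(2a^2-3a-1))$.
\end{proof}

\section{Proof of Theorem \ref{thm:empty}}

Let $X\subset\p(V)$ be as in Theorem \ref{thm:empty}, with normal bundle $\NN$, and put $e=c-1$. Let $C\subset V$ be the punctured affine cone, with tangent spaces $T_x\subset V$. We view $s\in H^0(\OO_X(2))$ as a function on $C$. Let $\gamma$ be the map from the conormal variety $\{(x,[\alpha]):\alpha|_{T_x}=0\}$ to $\p(V^*)$, and let $\tau$ be the largest dimension of a fibre of $\gamma$.

We use the following known facts.
\begin{itemize}
\item $\tau\leq e$, and $X$ is linearly normal since $n>2e$. The Gauss map of a smooth non-linear variety is finite \cite{zak}.
\item The general fibre of $\gamma$ is a linear space. If its dimension is positive, it has the parity of $n$ \cite[Theorem 2.4]{ein}.
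\end{itemize}
Our hypotheses give
\begin{equation}\label{eq:tau}
n\geq2e+\tau+1.
\end{equation}

The plan is to lift $ds$ to a linear function $C\to V^*$. Three lemmas show how to obtain this from a lift along a subvariety.

\begin{lem}\label{lem:cone}
Let $\varphi\colon\Omega\to X$ be a generically finite morphism from an integral projective variety. Let $\xi$ be a section of $V^*\otimes\varphi^*\OO(1)$ whose restriction to $T_x$ is $ds_x$. Near a general point $x$, regard $\xi$ as a $V^*$-valued function on the cone over $\varphi(\Omega)$, and let $H$ be the tangent space to that cone. Then
\[
ds_y(a)=d\xi_x(a)(y)\qquad\text{for general $y\in C$ and all $a\in H\cap T_y$.}
\]
\end{lem}

\begin{proof}
On the line $\langle x,y\rangle$ there is a unique quadratic form $t$ with differential $\xi(x)$ at $x$ and value $s(y)$ at $y$. Locally on $\Omega$, choose quadrics $q$ with $dq_x=\xi(x)$. Then
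\[
t(p)=q(p)+(s-q)(y)\,\frac{(p\wedge x)^2}{(y\wedge x)^2},
\]
and $(s-q)(y)$ vanishes to order two along $y=x$. So $t$ is regular on the tautological $\p^1$-bundle over the blow-up of $\Omega\times X$ along the graph of $\varphi$. That bundle is complete, so $t$ is locally constant on its fibres over $\p^r$.

Thus $t(x+y)=s(x)+\xi(x)(y)+s(y)$ is locally constant on the fibres of $(x,y)\mapsto x+y$. By generic smoothness its derivative along $(a,-a)$ vanishes at a general point. Since $\xi(x)(a)=ds_x(a)$, this is the stated identity.
\end{proof}

\begin{lem}\label{lem:count}
Let $j\in\{0,1\}$, and let $\p(\Lambda)\subset\p^r$ be a linear space of dimension $\lambda\geq e+j$. Suppose that $\Lambda+T_y\neq V$ along a subvariety $R\subset X$ of codimension $j$. Then $j=1$, and $X\cap\p(\Lambda)$ contains a subvariety of dimension at least $\lambda-1$ at whose points $\Lambda\subset T_x$.
\end{lem}

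\begin{proof}
Choose an irreducible subvariety $D$ of the conormal variety which has dimension $n-j$, maps onto $R$, and satisfies $\alpha|_\Lambda=0$. The hyperplanes $\alpha$ lie in a $\p^{r-\lambda-1}$, so $n-j\leq\tau+r-\lambda-1$. By \eqref{eq:tau} and $e\geq2$ this gives $\lambda<n-j$. In particular $R\not\subset\p(\Lambda)$.

Projection from $\Lambda$ maps $D$ rationally into the conormal variety of the image of $R$, which has dimension $r-\lambda-2$. So a component $\Phi$ of a general fibre has dimension
\[
f\geq\lambda-e+1-j\geq1.
\]
Along $\Phi$ the hyperplane $\alpha$ is constant, and the point $y$ moves in a linear space containing $\p(\Lambda)$ as a hyperplane. Hence the closure of $\Phi$ meets $\p(\Lambda)$ in dimension $f-1$. We obtain an irreducible $(n-j-1)$-dimensional family of pairs $(\Phi,x)$ with $x\in\overline\Phi\cap\p(\Lambda)$.

Let $S$ be the closure of the locus of $x$, and put $b=\dim S$. Let $\rho\leq c$ be the codimension of $\Lambda+T_x$ for general $x\in S$. Since $S\subset X\cap\p(\Lambda)$, we have
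\[
b\leq\lambda-(c-\rho).
\]
The fibres $\Phi$ whose closures pass through $x$ fill a subset of $D$ of dimension $n-j-1-b+f$. Their hyperplanes contain $\Lambda+T_x$, so this dimension is at most $\rho-1+\tau$. By \eqref{eq:tau} we get
\[
b\geq\lambda+1-2j+(c-\rho).
\]
The two inequalities force $j=1$, $\rho=c$ and $b\geq\lambda-1$.
\end{proof}

\begin{lem}\label{lem:lift}
Let $\Lambda\subset V$ be a subspace such that $\Lambda+T_y=V$ outside a subset of codimension two in $X$. Let $\beta\colon\Lambda\to V^*$ be linear, and suppose that
\begin{equation}\label{eq:id}
ds_y(a)=\beta(a)(y)\qquad\text{for general $y\in C$ and all $a\in\Lambda\cap T_y$.}
\end{equation}
Then $s$ is the restriction of a quadric. If $s=0$ and $\beta\neq0$, then $X$ lies on a quadric.
\end{lem}

\begin{proof}
Where $\Lambda+T_y=V$, a unique $b(y,\cdot)\in V^*$ equals $ds_y$ on $T_y$ and $\beta(\cdot)(y)$ on $\Lambda$. This section of $V^*\otimes\OO_X(1)$ extends to $X$. By linear normality $b$ is a bilinear form on $V$, and Euler's formula gives $b(y,y)=2s(y)$.

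If $s=0$ and $\beta\neq0$, then $b\neq0$, and it remains to see that $b$ is not skew. Suppose it is. Differentiating $b(y,dy)=0$ on $C$ shows that each $T_y$ is isotropic. So the map $y\mapsto b(y,\cdot)$ has rank at most $c$ on $C$. The hyperplane $b(y,\cdot)$ is tangent to $X$ along a fibre of this map, whence $\tau\geq n-e>e$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:empty}]
A quadric through $X$ contains every $3$-secant line. So assume that the triple locus is empty. For every $s$ we construct $\Lambda$ and $\beta$ as in Lemma \ref{lem:lift}, with $\beta\neq0$ when $s=0$.

\textbf{Step 1:} \emph{Bitangent hyperplanes.} For $\zeta\subset X$ of length two, let $\kappa(\zeta)$ be the corank of $V\to H^0(\NN(-1)|_\zeta)$. Dually, it is the dimension of the space of $\alpha\in V^*$ that are conormal to $X$ along $\zeta$. We claim that the $\zeta$ with $\kappa(\zeta)>0$ whose line is not contained in $X$ form a family of dimension at most
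\begin{equation}\label{eq:bit}
r-2+\tau\leq2n-e-2.
\end{equation}

Let $\zeta=x_1+x_2$ be reduced. General fibres of $\gamma$ are linear, so $(x_1,\alpha)$ lies in a proper closed subset of the conormal variety. It depends on at most $r-2$ parameters, and $x_2$ on at most $\tau$ more.

A non-reduced $\zeta$ is a direction in $\ker d\gamma$. The locus where this kernel has dimension $l$ has image of dimension at most $r-1-l$. So that locus has dimension at most $r-1-l+\tau$, and the direction adds $l-1$. This proves the claim.

\textbf{Step 2:} \emph{A family of $3$-secant lines.} In Steps 2--4 we assume that some $3$-secant line is not contained in $X$. Let $\mathcal Z$ be the scheme of tuples $(L,x_0,x_1,x_2)$ with $x_0+x_1+x_2\subset L\cap X$. Choose a component $Z$ whose general line is not contained in $X$. As in \eqref{eq:dim}, $\dim Z\geq2n-e$. By \eqref{eq:bit}, among lines not contained in $X$, the condition $\kappa(x_i+x_j)>0$ has codimension at least two in $Z$.

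Locally write $x_i=x_0+z_iv$ with $v\in V$, and let $F=0$ be $c$ local equations of $C$. Then $\mathcal Z$ is defined by $x_0\in C$ and
\[
F(x_0+zv)/z\equiv0\pmod{(z-z_1)(z-z_2)}.
\]
The derivative of these $2c$ equations in $v$ has corank $\kappa(x_1+x_2)$. Where this corank is zero, $\mathcal Z$ is smooth of dimension $2n-e$, and $z_1,z_2$ can be varied freely. So a general member of $Z$ has distinct points.

Moreover, a general line of $Z$ is nowhere tangent to $X$. Otherwise, after renumbering, it would be tangent at a point $x_3\notin\{x_1,x_2\}$. The tuples $(L,x_3,x_1,x_2)$ would then fill a smooth open subset of $\mathcal Z$. On it, forgetting $x_3$ would be quasi-finite and everywhere ramified, which cannot happen in characteristic zero.

The lines of $Z$ sweep out a variety $Y\neq\p^r$. Let $P=[p]\in Y$ be general, so that $P\notin X$. Let $\Omega$ be the normalization of a component of the fibre of $I_Z\to Y$ over $P$. The three maps $x_i\colon\Omega\to X$ are finite, and
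\[
w:=\dim\Omega\geq(2n-e+1)-(r-1)=n-2e+1\geq c.
\]

\textbf{Step 3:} \emph{Lifting $ds$ along $\Omega$.} The graph of the interpolant $t$ is finite over $Y$, and $t$ is constant on $\Omega$. So near a general point of $\Omega$, $t$ is the pull-back of a fixed holomorphic function on the cone over $Y$ near $p$. Extend its differential at $p$ to $\xi_p\in V^*$. If $s=0$, take $\xi_p$ to be a non-zero conormal vector to $Y$.

At a general point of $\Omega$, choose vectors with $x_0+x_1+x_2=0$ and write $p=\sum a_ix_i$. The $a_i$ are distinct. With $b_i=\prod_{j\neq i}(a_i-a_j)$ we have $t(p)=\sum b_is(x_i)$. Varying the $x_i$ with the $a_i$ fixed gives
\[
\sum_i(b_i\,ds_{x_i}-a_i\xi_p)(u_i)=0\qquad\text{whenever $u_i\in T_{x_i}$ and $\textstyle\sum u_i=0$.}
\]
So there is $\theta\in V^*$ such that each $\xi_i=(a_i\xi_p+\theta)/b_i$ restricts to $ds_{x_i}$. Since $\sum1/b_i=\sum a_i/b_i=0$ and $\sum a_i^2/b_i=1$, we get $\sum\xi_i=0$ and $\sum a_i\xi_i=\xi_p$. Thus there is a linear map $\xi\colon L\to V^*$, with $L$ viewed as a subspace of $V$, such that
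\[
\xi(p)=\xi_p,\qquad \xi(x_i)|_{T_{x_i}}=ds_{x_i}.
\]

Keep only the conditions at $p$ and along the scheme $x_1+x_2$. They form a linear system for $\xi$ whose homogeneous part is injective wherever $\kappa(x_1+x_2)=0$. It is solvable generically, so it has a unique regular solution on that open set. By Step 2 the complement has codimension at least two in the normal variety $\Omega$. Hence $\xi$ is regular on $\Omega$, and Lemma \ref{lem:cone} applies to each map $x_i\colon\Omega\to X$.

\textbf{Step 4:} \emph{The subspace $\Lambda$.} The lines of $\Omega$ form a cone with vertex $P$. Let $\p(\Lambda)$ be its tangent space along a general line $L$. It has dimension $\lambda=w+1$. Locally $\xi$ is a function on the affine cone, homogeneous of degree one, and $\xi(v+ap)=\xi(v)+a\xi_p$. Its differential $\beta\colon\Lambda\to V^*$ is therefore constant along $L\setminus\{P\}$, and $\beta(p)=\xi_p$.

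Let $H_i\subset T_{x_i}$ be the tangent space to the cone over the locus of $x_i$. It is a hyperplane of $\Lambda$ that meets $L$ only at $x_i$. By Lemma \ref{lem:cone}, the identity \eqref{eq:id} holds on each $H_i\cap T_y$. The space $\p(H_0\cap H_1)$ has dimension $w-1\geq e$, so Lemma \ref{lem:count} gives $(H_0\cap H_1)+T_y=V$ for general $y$. It follows that $H_0\cap T_y$ and $H_1\cap T_y$ span $\Lambda\cap T_y$. This proves \eqref{eq:id}.

Suppose that $\Lambda+T_y\neq V$ along a divisor. The subvariety given by Lemma \ref{lem:count} has codimension at most one in $\p(\Lambda)$, so it meets $L$. Then $L$ is tangent to $X$, against Step 2. Hence Lemma \ref{lem:lift} applies.

\textbf{Step 5:} \emph{The remaining case.} Now assume that every $3$-secant line lies in $X$. Let $x\in X$ be general. The lines on $X$ through $x$ are free, and they form a smooth scheme $M\subset\p^{n-1}$. As a set, $M$ is the base scheme $M'$ of the $c$ quadrics of the second fundamental form. So its components have dimension at least $n-1-c\geq e+\tau-1$.

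The Jacobian matrix of these quadrics at a line $L$ has corank $\kappa(2x)$, where $2x\subset L$. Since $L$ is free, $V\to H^0(\NN(-1)|_L)$ is onto. Hence
\[
\kappa(2x)=h^1(\NN(-3)|_L)=h^0(\NN^*(1)|_L),
\]
which counts the hyperplanes tangent to $X$ along $L$. The lines through $x$ having such a hyperplane form a family of dimension at most $e+\tau-1$. Equality requires the general fibre of $\gamma$ to have dimension $\tau>0$, and parity excludes this when $n=2e+\tau+1$. So these lines fill no component of $M$.

Thus $M'$ is a generically reduced complete intersection, hence reduced, and $M'=M$. It is irreducible of dimension $n-1-c\geq2$, and $h^0(\NN^*(1)|_L)=0$ for every $L\in M$. From $\dim M=r-1-\deg\NN|_L$ we get $\deg\NN|_L=2c$. Therefore $\NN|_L\cong\OO(2)^c$.

Let $\Omega$ be the universal line over $M$. Choose a lift of $ds_x$ to $V^*$, non-zero if $s=0$. Lifts of $ds$ form a torsor under $\NN^*(2)$, which is trivial on each $L$. So the chosen lift extends uniquely along each $L$, and we get a section $\xi$ on $\Omega$. Let $\p(\Lambda)$ be a general tangent space to the cone swept out by these lines, and put $\beta=d\xi$. Then $\lambda=n-c\geq c$, and \eqref{eq:id} holds by Lemma \ref{lem:cone}. If $s=0$, then $\beta\neq0$ by Euler's formula.

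Finally, $\Lambda\subset T_x$, and $X\cap\p(T_x)$ is the cone over $M$. Since $\kappa=0$ along its lines, the tangent space to this cone at a point $x'\neq x$ is $T_x\cap T_{x'}$. So if $x'\in X\cap\p(\Lambda)$ and $\Lambda\subset T_{x'}$, that tangent space is $\Lambda$. The Gauss map of $M$ is finite, so such points lie on finitely many lines. As $\lambda-1\geq2$, Lemma \ref{lem:count} shows that $\Lambda+T_y=V$ outside codimension two. Lemma \ref{lem:lift} ends the proof.
\end{proof}

\section{Final remarks}\label{fr}

Proposition \ref{prop:trace} does not require the secant lines to be true. It shows that any integral $X$ is $k$-normal once the $(k+1)$-secant lines through a general point form a family of dimension at least $c$. By Theorem \ref{thm:sharp}, dimension $c-1$ is never enough.

Theorems \ref{thm:main}--\ref{thm:nec} give the exact range of dimensions in which a non-empty true multiple locus forces normality. For smooth varieties we leave three questions open.
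\begin{enumerate}
\item For $k\geq3$ we do not prove Zak's conjecture when the $(k+1)$-tuple locus is empty. By Theorem \ref{thm:nec}, an argument valid for all $k$ has to use smoothness.
\item We do not classify the smooth varieties attaining equality in Theorem \ref{thm:main}(i). Theorem \ref{thm:sharp} shows that for $c\geq3$ the integral ones do not form a bounded family.
\item We have not removed the tangency assumption from Theorem \ref{thm:empty} when $n=3(c-1)$.
\end{enumerate}

\end{document}
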